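\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{^{\mathsf{T}}}
\newcommand{\enc}{\langle\mathrm{enc}\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}

\newcommand{\defproblem}[3]{\par\vspace{3mm}\noindent\fbox{%
\begin{minipage}{0.95\textwidth}#1\\ {\bf Input:} #2\\ {\bf Task:} #3\end{minipage}}\par\vspace{3mm}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Tight FPT Algorithm for \\ Minimum-Cost Matroid Bases of Exact Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
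Given a matroid whose elements have arbitrary costs and weights in $\{0,\dotsc,\Delta\}$, we look for a cheapest basis whose weight equals a given target. We give a deterministic algorithm with running time $2^{O(\Delta)}$ times a polynomial. An unconditional lower bound on oracle queries shows that only the constant in the exponent can be improved.

The FPT algorithm of Eisenbrand, Rohwedder, and W\k{e}grzycki has parameter dependence $\Delta^{O(\Delta)}$ and does not handle costs. Our method also proves the proximity conjecture of H\"orsch, Imolay, Mizutani, Oki, and Schwarcz for group-labeled matroids, in a stronger form with costs. We encode basis exchanges as a multi-choice problem and analyze it modulo a pivot, adapting an idea of Rohwedder from scheduling. Fixed-parameter tractability extends to several weight constraints.
\end{abstract}

\section{Introduction}\label{sec:intro}
We study the minimum-cost basis problem with one additional linear equation. Each of the $n$ elements of a matroid has a cost and a small integral weight, and only bases of a prescribed total weight are feasible. We write $c(X)$ and $w(X)$ for the total cost and weight of a set $X$, and $\enc$ for the encoding length of the input.

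\defproblem{Minimum-Cost Exact Basis}{A matroid on $E=\{1,\dotsc,n\}$ given by an independence oracle, $\Delta\in\N$, costs $c:E\to\Z$, weights $w:E\to\{0,\dotsc,\Delta\}$, and $W\in\Z$.}{Among all bases $B$ with $w(B)=W$, find one that minimizes $c(B)$, or report that there is none.}

Negative weights can be removed by a shift, because all bases have the same size. A budget $w(B)\le W$ can be handled by trying all targets.

Exact problems of this kind go back to Papadimitriou and Yannakakis~\cite{PY}, who asked about spanning trees. Gabow and Tarjan~\cite{GT} treated the case $\Delta=1$. For larger $\Delta$, call the vector that counts the elements of each weight in a basis its \emph{profile}. A cheapest basis with a given profile can be found by weighted matroid intersection~\cite{Schrijver}, and trying all profiles takes time $n^{O(\Delta)}\enc^{O(1)}$.

Eisenbrand, Rohwedder, and W\k{e}grzycki~\cite{ERW} proved that the problem \emph{without costs} is fixed-parameter tractable (FPT). They show that some solution is within $\Delta^{O(1)}$ exchanges of an LP solution, which gives a running time of
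\[
\Delta^{O(\Delta)}\,n^{O(1)} .
\]
On the other side, a construction of Doron-Arad, Kulik, and Shachnai~\cite{DKS} shows that $2^{\Omega(\Delta)}$ oracle queries are needed. This leaves two questions. Is the problem with costs FPT, and what is the right dependence on $\Delta$? To the best of our knowledge, both were open.

A parallel line of work takes the weights from an abelian group $G$. Liu and Xu~\cite{LX} conjectured that if a basis of a prescribed weight exists, then there is one within $|G|-1$ exchanges of any given basis. They proved this for cyclic groups whose order is a prime power or a product of two primes. They also raised the version with costs and solved it for strongly base orderable matroids and for very small groups. A bound polynomial in $|G|$, without costs, was obtained in~\cite{ERW}.

H\"orsch, Imolay, Mizutani, Oki, and Schwarcz~\cite{HIMOS} proposed a more general statement, the \emph{proximity conjecture}. It says that $|F|$ exchanges suffice to reach a basis whose weight avoids a forbidden set $F\subseteq G$, provided that such a basis exists. Among the known cases are ordered groups~\cite{HIMOS}, sparse paving matroids, and $|F|\le4$~\cite{GMOSY}.

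\paragraph{Our contribution.}
We answer both questions on Minimum-Cost Exact Basis.

\begin{theorem}\label{thm:main}
Minimum-Cost Exact Basis can be solved deterministically in time $2^{O(\Delta)}\enc^{O(1)}$.
\end{theorem}

On the way we treat group weights, where the argument is shorter. The next theorem with $c=0$ is the proximity conjecture.

\begin{theorem}\label{thm:group}
Let $w:E\to G$ take values in an abelian group, let $F\subseteq G$ be finite, and let $A$ be any basis of minimum cost. If some basis has weight outside $F$, then among the cheapest such bases there is one, $B$, with $|A\setminus B|\le|F|$.
\end{theorem}

The bound is attained by $k$ disjoint pairs of parallel elements with weights $0,1\in\Z$, zero costs, and $F=\{0,\dotsc,k-1\}$, starting from the basis of weight $0$. Taking $F$ to be the complement of a single element gives the conjecture of Liu and Xu, also with costs.

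\begin{corollary}\label{cor:group}
For weights in a finite abelian group $G$, a cheapest basis of prescribed weight can be found in time $2^{O(|G|)}\enc^{O(1)}$.
\end{corollary}

For integer weights we need to understand the following problem, which does not involve matroids. An \emph{entry} of a family of sets is a pair consisting of one of the sets and one of its members. Thus a number is counted once for each set that contains it.

\defproblem{Multi-Choice Zero-Sum}{$\Delta\in\N$ and sets $D_1,\dotsc,D_r\subseteq\{-\Delta,\dotsc,\Delta\}$.}{Choose at most one entry from each set, and at least one entry overall, such that the chosen numbers sum to zero.}

\begin{theorem}\label{thm:zero}
Every instance of Multi-Choice Zero-Sum with at least $401\Delta$ positive entries and at least $401\Delta$ negative entries has a solution.
\end{theorem}

We have not optimized the constant. For singleton sets such a statement is classical, see the one-dimensional case of~\cite{EW}. Applying it to one entry per set would give a threshold of order $\Delta^2$, which is too weak for \cref{thm:main}.

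Finally, we consider weights in $\{0,\dotsc,\Delta\}^m$ with a target $W\in\Z^m$. Here we obtain an FPT algorithm with costs, but we do not claim that its running time is optimal. The version without costs was solved in~\cite{ERW}.

\begin{theorem}\label{thm:multi}
With $m$-dimensional weights, Minimum-Cost Exact Basis can be solved in time $(2m\Delta)^{O(m(m+d))}\enc^{O(1)}$, where $d\le(\Delta+1)^m$ is the number of distinct weight vectors.
\end{theorem}

\paragraph{Other related work.}
For linear matroids, algebraic methods give randomized pseudopolynomial algorithms~\cite{CGM}. They do not give a polynomial dependence on costs that are encoded in binary.

Schrijver and Seymour~\cite{SS} were the first to bound the number of distinct basis weights by additive combinatorics. Their conjectured extension to all abelian groups is known in special cases~\cite{DGM}, and these underlie the results of Liu and Xu. We neither use nor prove that conjecture. Long arithmetic progressions in sums of sets of equal size were found by Szemer\'edi and Vu~\cite{SV} and by Lev~\cite{Lev}. We need a version for sets of different sizes and prove it directly.

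\paragraph{Overview of techniques.}
Our starting point is Rohwedder's algorithm for makespan minimization~\cite{Rohwedder}. It replaces an exact load constraint by a congruence modulo a pivot $a$ and models the result as a multi-choice program. Jobs are moved in bundles whose size is divisible by $a$, and a reservoir of jobs of size $a$ restores the exact load at the end.

Two things prevent a direct transfer. First, basis exchanges cannot be combined freely. In \cref{sec:model} we show that they can once elements of equal weight are treated as interchangeable, at the price of getting a multi-choice problem. This already gives \cref{thm:group}. Second, with only $O(\Delta)$ entries no value needs to occur often, so there may be no reservoir of identical items. In \cref{sec:zero} a progression of multiples of the pivot takes its place. In \cref{sec:main} we vary a Lagrange multiplier until both signs have few entries, and then enumerate profiles as in~\cite{LX,ERW}. \Cref{sec:multi} deals with several constraints.

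\section{Multi-Choice Formulation}\label{sec:model}
In this section the weights lie in an arbitrary abelian group $G$. We write $\rk$ and $\cl$ for the rank function and the closure of the matroid.

Let $\prec$ be a linear order on $E$. Its \emph{greedy basis} $A$ consists of the elements that are not in the closure of their predecessors. We say that $\prec$ \emph{sorts} a cost function if the costs are nondecreasing along $\prec$. In this case $A$ has minimum cost. Conversely, every basis of minimum cost is the greedy basis of a sorting order that breaks ties in its favor.

\subsection{Construction}
Fix an order $\prec$ with greedy basis $A$, and any basis $B$. For $b\in B$ let $B_{\prec b}=\{b'\in B: b'\prec b\}$. For $X\subseteq E$ and $g\in G$ define
\[
J(X)=\{b\in B : b\in\cl(X\cup B_{\prec b})\},
\qquad
A_g=\{e\in A\setminus B : w(e)=g\}.
\]
An \emph{option} is a pair $(b,g)$ with $b\in J(A_g)$, and its \emph{shift} is $g-w(b)$. It stands for replacing $b$ by some element of weight $g$, without specifying which one.

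Let $D_b$ be the set of shifts of the options with first component $b$. Different options at $b$ have different shifts, so the options correspond exactly to the entries of $(D_b)_{b\in B}$. A \emph{selection} is a set of options with pairwise different first components. Its shift is the sum of their shifts.

\subsection{Analysis}
\begin{lemma}\label{lem:count}
If $X\subseteq X'$, then $J(X)\subseteq J(X')$. Moreover, $|J(X)|=\rk(X)$ for all $X\subseteq E$. In particular, there are exactly $|A\setminus B|$ options.
\end{lemma}
\begin{proof}
The first claim holds because the closure is monotone. For the second, add the elements of $B$ to $X$ in the order $\prec$. The rank grows from $\rk(X)$ to $|B|$. It stays the same at the elements of $J(X)$ and grows by one at the others. Hence $|B|-|J(X)|=|B|-\rk(X)$. The last claim follows since the sets $A_g$ are independent and partition $A\setminus B$.
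\end{proof}

To turn a selection into a basis we use Rado's theorem.

\begin{proposition}[Rado~\cite{Rado}]
Let $(X_i)_{i\in I}$ be a finite family of subsets of $E$ such that $\rk(\bigcup_{i\in I'}X_i)\ge|I'|$ for all $I'\subseteq I$. Then there are distinct elements $x_i\in X_i$ that form an independent set.
\end{proposition}

\begin{lemma}\label{lem:realize}
Let $\{(b,g_b):b\in Y\}$ be a selection with shift $s$. Then $Y\cap A=\emptyset$, and there are distinct elements $e_b\in A_{g_b}$ with $e_b\prec b$ such that
\[
B'=(B\setminus Y)\cup\{e_b:b\in Y\}
\]
is a basis. Consequently, $w(B')=w(B)+s$ and $|A\setminus B'|=|A\setminus B|-|Y|$, and $B'$ is at most as expensive as $B$ under every cost function that $\prec$ sorts.
\end{lemma}
\begin{proof}
Let $b\in Y$, and choose an inclusion-minimal $X_b\subseteq A_{g_b}$ with $b\in J(X_b)$. This set is nonempty because $B$ is independent. Let $e$ be its last element. Note that $e\ne b$, since $e\notin B$. By minimality and the exchange property of the closure,
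\[
e\in\cl\big((X_b\setminus\{e\})\cup B_{\prec b}\cup\{b\}\big).
\]
If $b\prec e$, then $e$ is spanned by its predecessors, which contradicts $e\in A$. So all elements of $X_b$ precede $b$. Then $b$ is spanned by its predecessors, and $b\notin A$.

For $b\in B\setminus Y$ put $X_b=\{b\}$. Now $b\in J(X_b)$ holds for every $b\in B$. For $I\subseteq B$, \cref{lem:count} gives
\[
\rk\Big(\bigcup_{b\in I}X_b\Big)=\Big|J\Big(\bigcup_{b\in I}X_b\Big)\Big|\ge|I| .
\]
Rado's theorem yields an independent set of size $|B|$ with one representative of each $X_b$. This is the basis $B'$.
\end{proof}

For group weights, the resulting multi-choice problem is handled by a classical inequality.

\begin{proposition}[Scherk~\cite{Scherk}]
Let $X,Y$ be finite subsets of an abelian group that both contain $0$. If $x+y=0$ with $x\in X$ and $y\in Y$ implies $x=y=0$, then $|X+Y|\ge|X|+|Y|-1$.
\end{proposition}

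\begin{proof}[Proof of \cref{thm:group}]
Choose an order that sorts $c$ and has greedy basis $A$. Among the cheapest bases with weight outside $F$, let $B$ minimize $|A\setminus B|$.

By \cref{lem:realize}, a nonempty selection with shift $s$ yields a basis of weight $w(B)+s$ that is closer to $A$ and not more expensive. Therefore $w(B)+s\in F$, and in particular $s\ne0$. It follows that no $D_b$ contains $0$, and that $0$ has only the trivial representation in the sumset
\[
S=\sum_{b\in B}(D_b\cup\{0\}).
\]
Applying Scherk's inequality to one summand after another, and then \cref{lem:count}, we get $|S|\ge1+\sum_b|D_b|=1+|A\setminus B|$. Every nonzero $s\in S$ satisfies $w(B)+s\in F$. Hence $|A\setminus B|\le|S|-1\le|F|$.
\end{proof}

If $|A\setminus B|\le k$, then the profiles of $A$ and $B$ have $\ell_1$-distance at most $2k$. With $d$ distinct weights, the number of integer vectors within this distance of a given one is at most
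\begin{equation}\label{eq:profiles}
2^d\binom{2k+d}{d}\le 4^{k+d}.
\end{equation}
For \cref{cor:group} we compute a cheapest basis $A$ and apply this with $d\le|G|$ and $k=|G|-1$. We run weighted matroid intersection for each of these profiles that has the prescribed weight.

\section{Multi-Choice Zero-Sum}\label{sec:zero}
We now prove \cref{thm:zero}. Only the existence of a solution is needed later.

For a family $\D$ of sets of positive integers, let $\Sigma(\D)$ be the set of sums obtained by choosing at most one entry from each set. The \emph{mass} $\mu(\D)$ is the sum of the maxima of the nonempty sets. It is the largest element of $\Sigma(\D)$, and it is at least the number of entries.

\subsection{Construction}\label{sec:construction}
Take the shortest prefix of $D_1,\dotsc,D_r$ that has at least $200\Delta$ entries of one sign. A single set has at most $\Delta$ entries of each sign, so this prefix has fewer than $201\Delta$ entries of the other sign. The remaining sets therefore have at least $200\Delta$ entries of the other sign.

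Keep only the entries of the respective sign in the two parts, and pass to absolute values. We get two families $\D$ and $\D'$ of subsets of $\{1,\dotsc,\Delta\}$, each with at least $200\Delta$ entries. We name them so that $\mu(\D)\le\mu(\D')$. It suffices to find a positive number in $\Sigma(\D)\cap\Sigma(\D')$.

\paragraph{Phase I.}
The \emph{pivot} $a$ is the largest positive integer that divides at least $100\Delta(1+1/a)$ entries of $\D$. It exists because $1$ qualifies, and $a\le\Delta$. We will show that $\Sigma(\D)$ contains a \emph{reservoir}
\begin{equation}\label{eq:reservoir}
\{as,\ a(s+1),\ \dotsc,\ a(s+\Delta)\}\qquad\text{for some integer } s\ge1 .
\end{equation}

\paragraph{Phase II.}
For $\D'$ we now only need to control the sum modulo $a$. Take the maximum of each nonempty set of $\D'$. As long as $a$ of these numbers are unused, pick a nonempty \emph{bundle} of at most $a$ of them whose sum is divisible by $a$. Such a bundle exists by the pigeonhole principle applied to prefix sums.

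\paragraph{Phase III.}
Add up bundles until their total is at least $as$, and match this total with an element of the reservoir.

\subsection{Analysis}
The main work is to establish~\eqref{eq:reservoir}. Discard the entries of $\D$ that are not divisible by $a$, and divide the others by $a$. Call the resulting family $\D_0$. It has at least $100\Delta$ entries, all of them at most $\delta:=\Delta/a$.

Let $p$ be a prime. By the maximality of $a$, the number of entries of $\D_0$ that are not divisible by $p$ is at least
\begin{equation}\label{eq:primitive}
100\Delta\Big(1+\frac1a\Big)-100\Delta\Big(1+\frac1{ap}\Big)\ge50\delta .
\end{equation}
This step resembles the removal of almost-divisors in dense Subset Sum~\cite{GM}. We first show that the property survives a partition of the family.

\begin{lemma}\label{lem:split}
The sets of $\D_0$ can be partitioned into families $\D_1,\dotsc,\D_5$ such that, for every prime $p$, each family has at least $2\delta$ entries not divisible by $p$.
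\end{lemma}
\begin{proof}
Add empty sets until the number of sets is divisible by five. Sort the sets by size and cut the list into blocks of five. Distribute each block over the five families by an independent, uniformly random bijection.

Fix a prime $p$ and one family. Let $f(D)$ be the number of members of a set $D$ that are not divisible by $p$. Then $|D|-\delta/p\le f(D)\le|D|$. If the smallest set in the block of $D$ has size $\sigma$, put $f'(D)=\min\{f(D),\sigma\}$. Within a block, the values of $f'$ are nonnegative and lie in $[\sigma-\delta/p,\sigma]$.

The difference $f(D)-f'(D)$ is at most the difference between the largest and the smallest size in the block. Since the list is sorted, these size differences add up to at most $\delta$ over all blocks. Let $Z$ be the sum of $f'$ over the sets that our family receives. By~\eqref{eq:primitive},
\[
\mathbb E[Z]\ge\frac{50\delta}{5}-\delta=9\delta .
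\]
The variable $Z$ is a nonnegative constant plus a sum of independent variables with values in $[0,\delta/p]$. The Chernoff bound gives
\[
\Pr[Z<2\delta]\le\exp\Big(-\frac12\Big(\frac79\Big)^2\,\frac{\mathbb E[Z]}{\delta/p}\Big)\le e^{-2p}.
\]
As $f\ge f'$ and $5\sum_{p\ge2}e^{-2p}<1$, some outcome works for all primes and all five families.
\end{proof}

The \emph{stabilizer} of a subset $X$ of an abelian group is the subgroup of all $g$ with $X+g=X$.

\begin{proposition}[Kneser~\cite{Kneser}]
Let $X_1,\dotsc,X_k$ be nonempty subsets of a finite abelian group. If $X_1+\dotsb+X_k$ has trivial stabilizer, then it has at least $1+\sum_i(|X_i|-1)$ elements.
\end{proposition}

\begin{lemma}\label{lem:cover}
For each $j\in\{1,\dotsc,5\}$ and each positive integer $\ell\le\delta$, the set $\Sigma(\D_j)$ meets every residue class modulo $\ell$.
\end{lemma}
\begin{proof}
Suppose it does not. The stabilizer of its image in $\Z/\ell\Z$ is generated by a divisor $h\ge2$ of $\ell$. The image in $\Z/h\Z$ is then a proper subset with trivial stabilizer. By Kneser's theorem,
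\[
\sum_{D\in\D_j}\big|(D\bmod h)\setminus\{0\}\big|\le h-2 .
\]
A residue class modulo $h$ contains at most $\lceil\delta/h\rceil\le2\delta/h$ integers of $[1,\delta]$. So fewer than $2\delta$ entries of $\D_j$ are not divisible by $h$. This contradicts \cref{lem:split} for any prime factor of $h$.
\end{proof}

The next proof uses a growth argument familiar from~\cite{LS,Lev}.

\begin{lemma}\label{lem:reservoir}
The set $\Sigma(\D)$ contains a reservoir~\eqref{eq:reservoir}.
\end{lemma}
\begin{proof}
Number the families so that their masses satisfy $\mu_1\le\dotsb\le\mu_5$. A \emph{hole} of a finite set $Y$ of nonnegative integers is an integer in $[0,\max Y]\setminus Y$.

Suppose that $Y$ meets every residue class modulo $\ell$, and pass to $Y\cup(Y+\ell)$. The maximum grows by $\ell$, and every class gains an element above its previous largest one. So the number of holes does not increase.

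Start with $\Sigma(\D_1)$, which has at most $\mu_1$ holes. Apply this step with $\ell=\max D$ for each nonempty $D\in\D_3$, as \cref{lem:cover} allows. We obtain a set $Y_1$ with maximum $L_1=\mu_1+\mu_3$ and at most $\mu_1$ holes. In the same way, $\Sigma(\D_2)$ and the sets of $\D_4$ and $\D_5$ yield a set $Y_2$ with maximum $L_2=\mu_2+\mu_4+\mu_5$ and at most $\mu_2$ holes. The two constructions use different sets of $\D_0$, so $Y_1+Y_2\subseteq\Sigma(\D_0)$.

Put $s=\mu_1+\mu_2\ge1$, and note that $L_1,L_2\ge s$. An integer $t$ with $s\le t\le L_1+L_2-s$ has
\[
\min\{t,\ L_1,\ L_2,\ L_1+L_2-t\}+1\ge s+1
\]
representations $t=y_1+y_2$ with integers $y_i\in[0,L_i]$. At most $s$ of them involve a hole, so $t\in Y_1+Y_2$. Finally, $L_1+L_2-s\ge s+\mu_5$ and $\mu_5\ge\mu(\D_0)/5\ge\Delta$. Thus $\Sigma(\D_0)$ contains $s,\dotsc,s+\Delta$. Multiplying by $a$ proves the lemma.
\end{proof}

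\begin{proof}[Proof of \cref{thm:zero}]
By \cref{lem:reservoir} we have $\mu(\D')\ge\mu(\D)\ge a(s+\Delta)$. Phase~II leaves fewer than $a$ numbers unused, and their sum is less than $a\Delta$. Hence the bundles sum to more than $as$, and Phase~III terminates.

Each bundle has sum at most $a\Delta$. The total reached in Phase~III is therefore a multiple of $a$ in $[as,a(s+\Delta)]$. It is positive, it belongs to $\Sigma(\D')$, and it lies in the reservoir.
\end{proof}

\section{Main Result}\label{sec:main}
We return to weights in $\{0,\dotsc,\Delta\}$. Replace $c(e)$ by $2^{n+1}c(e)+2^e$. Afterwards different sets have different costs, and an optimal solution for the new costs is optimal for the old ones. Suppose that the instance is feasible, and let $B$ be its unique optimal solution.

We sweep a Lagrange multiplier, a standard tool for bicriteria problems~\cite{RG}. For $\lambda\in\R$ let $c_\lambda=c+\lambda w$. As $\lambda$ decreases from $+\infty$ to $-\infty$, the order that sorts $c_\lambda$ changes only where some values tie. At such a point we reverse each group of tied elements by swaps of neighbors. Every pair of elements is swapped at most once.

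This gives orders $\prec_0,\dotsc,\prec_q$ with $q\le\binom n2$, computable in polynomial time. Each of them sorts some $c_\lambda$, and consecutive ones differ by one swap of neighbors. The weights are nondecreasing along $\prec_0$ and nonincreasing along $\prec_q$. Let $A^i$ be the greedy basis of $\prec_i$.

\begin{lemma}\label{lem:sweep}
There is an index $i$ with $|A^i\setminus B|<804\Delta$.
\end{lemma}
\begin{proof}
Consider the options for $B$ and $\prec_i$. No nonempty selection has shift zero. Otherwise \cref{lem:realize} would give a basis $B'\ne B$ with $w(B')=W$ and $c_\lambda(B')\le c_\lambda(B)$, and hence $c(B')\le c(B)$.

Let $N_i^+$ and $N_i^-$ count the options with positive and with negative shift. By \cref{lem:count} and \cref{thm:zero},
\begin{equation}\label{eq:min}
N_i^++N_i^-=|A^i\setminus B|
\qquad\text{and}\qquad
\min\{N_i^+,N_i^-\}<401\Delta .
\end{equation}
By \cref{lem:realize}, for every option $(b,g)$ some element of weight $g$ precedes $b$. Therefore $N_0^+=0$ and $N_q^-=0$.

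We claim that $N_{i+1}^+\le N_i^++2\Delta$. Let $e,f$ be the swapped elements. All other elements keep their sets of predecessors, so the greedy basis is either unchanged or exchanges one of $e,f$ for the other. There are two cases.
\begin{itemize}
\item If $e,f\in B$, then the sets $A_g$ are unchanged, and so is $B_{\prec b}$ for $b\notin\{e,f\}$. Only options at $e$ and $f$ can be new. At most $2\Delta$ of these have positive shift.
\item Otherwise the order on $B$, and with it the map $J$, is unchanged. At most one element enters one of the sets $A_g$. By \cref{lem:count}, at most one option is new.
\end{itemize}

If $N_q^+<401\Delta$, we take $i=q$. If not, let $i$ be the first index with $N_i^+\ge401\Delta$. Then $N_i^+<403\Delta$ by the claim, and $N_i^-<401\Delta$ by~\eqref{eq:min}.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
For each $i$, enumerate the profiles within $\ell_1$-distance $1608\Delta$ of the profile of $A^i$. There are $2^{O(\Delta)}$ of them by~\eqref{eq:profiles}. For each one with total weight $W$, compute a cheapest basis with this profile, if there is one, by weighted matroid intersection with a partition matroid. Output the cheapest basis found.

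Every basis found is feasible. If the instance is feasible, then by \cref{lem:sweep} the profile of $B$ is among those tried.
\end{proof}

\paragraph{Lower bound.}
For completeness we include the argument in the style of~\cite{DKS}. Let $n=\Delta\ge4$, $w(e)=e$, and $r=\lfloor n/2\rfloor$. Choose $W$ so that the family $\mathcal F$ of $r$-element sets of weight $W$ is as large as possible. Then $|\mathcal F|\ge\binom nr/(n^2+1)=2^{\Omega(\Delta)}$.

No two members of $\mathcal F$ differ by a single exchange. Hence, for each $\mathcal F'\subseteq\mathcal F$, the $r$-element sets outside $\mathcal F'$ are the bases of a sparse paving matroid. The instance with $\mathcal F'=\mathcal F$ is infeasible. The instance with $\mathcal F'=\mathcal F\setminus\{S\}$ is feasible, and the two oracles differ only on the query $S$. So even a randomized algorithm needs $\Omega(|\mathcal F|)$ queries. Reading the weights modulo $n$ shows in the same way that the exponent in \cref{cor:group} is optimal for cyclic groups.

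\section{Multiple Weight Constraints}\label{sec:multi}
We finish with \cref{thm:multi}, where $w(e)\in\{0,\dotsc,\Delta\}^m$. Linear programming duality replaces the sweep. We also exchange elements in large bundles, in the spirit of~\cite{ERW} and of scaling for M-convex functions~\cite{MMS}.

We use two standard facts about the base polytope $P$~\cite{Schrijver}. Linear programs over $P$ with additional linear equations can be solved in polynomial time. Further, the points of $P$ that have a prescribed integral sum on each weight class form an integral polytope.

For $W'\in\Z^m$ let $\mathrm{LP}(W')$ be the problem of minimizing $c\T x$ over all $x\in P$ with $\sum_ex_ew(e)=W'$. We add $\varepsilon^e$ to $c(e)$, for a sufficiently small $\varepsilon>0$ of polynomial encoding length. Then each of these programs has at most one optimal solution, and optimal bases for the new costs are optimal for the old ones. Let $B$ be an optimal basis of weight $W$, and put $R=(m+1)(m\Delta)^m$.

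\begin{lemma}\label{lem:multi}
There is a basis $A$ with $|A\setminus B|<d^2R$ whose incidence vector is the optimal solution of $\mathrm{LP}(w(A))$.
\end{lemma}
\begin{proof}
Call a pair $(h,g)$ of weight vectors \emph{available} if some basis arises from $B$ by replacing $R$ elements of weight $h$ with $R$ new elements of weight $g$. Let $B_{hg}$ be the cheapest such basis, and let $\kappa_{hg}=c(B_{hg})-c(B)$. Consider the cone
\[
K=\Big\{y\ge0:\ \sum_{(h,g)\text{ available}}y_{hg}\,(g-h)=0\Big\}.
\]
We claim that $\kappa\T y\ge0$ for all $y\in K$. It suffices to check the extreme rays. By Cramer's rule, each is generated by an integer vector $y$ with at most $m+1$ nonzero coordinates, none larger than $(m\Delta)^m$. Thus $\|y\|_1\le R$. Writing $\chi$ for incidence vectors, the point
\[
\chi(B)+\sum_{(h,g)}\frac{y_{hg}}{R}\big(\chi(B_{hg})-\chi(B)\big)
\]
lies in $P$. It has an integral sum on each weight class, total weight $W$, and cost $c(B)+\kappa\T y/R$. By integrality, some basis of weight $W$ costs at most this much. The claim follows from the optimality of $B$.

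By Farkas' lemma there is $\lambda\in\R^m$ with $\kappa_{hg}+R\,\lambda\T(g-h)\ge0$ for all available pairs. In terms of $c_\lambda(e)=c(e)+\lambda\T w(e)$, this says that no replacement of the above kind decreases $c_\lambda(B)$.

Let $\prec$ sort $c_\lambda$, with ties broken in favor of the elements of $B$, and let $A$ be its greedy basis. Suppose that for some $h$ and $g$ there are $R$ options $(b,g)$ with $w(b)=h$. They form a selection. \Cref{lem:realize} replaces each such $b$ by an earlier element outside $B$, which has strictly smaller $c_\lambda$-value. This is a contradiction. So there are fewer than $d^2R$ options, and $|A\setminus B|<d^2R$ by \cref{lem:count}.

Finally, $A$ minimizes $c_\lambda$ over $P$. On the feasible region of $\mathrm{LP}(w(A))$ the functions $c$ and $c_\lambda$ differ by a constant, so $\chi(A)$ is optimal there.
\end{proof}

\begin{proof}[Proof of \cref{thm:multi}]
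Solve $\mathrm{LP}(W')$ for all $W'\in\Z^m$ with $\|W'-W\|_\infty\le d^2R\Delta$. By \cref{lem:multi} and uniqueness, one of the solutions is $\chi(A)$. For each integral solution, try all profiles of total weight $W$ that differ from its profile by at most $d^2R$ in every coordinate, using weighted matroid intersection. The profile of $B$ is among them.

Since $d^2R\Delta\le(2m\Delta)^{O(m)}$, there are $(2m\Delta)^{O(m^2)}$ linear programs, and $(2m\Delta)^{O(md)}$ profiles for each.
\end{proof}

\end{document}
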